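\documentclass[11pt]{article}

\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KL}{\mathrm{D}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ext}{\mathrm{Ext}}

\title{Two-Source Extractors with Negligible Error\\ for Polynomially Small Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct explicit two-source extractors with negligible error for $n$-bit sources of min-entropy $n^{3/4}(\log n)^{O(1)}$.
\end{abstract}

\section{Introduction}

A \emph{$k$-source} is a random variable in $\{0,1\}^n$ that takes no value with probability greater than $2^{-k}$. A function
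\[
\Ext : \{0,1\}^n \times \{0,1\}^n \to \{0,1\}^{\ell}
\]
is a \emph{two-source extractor} for entropy $k$ with error $\varepsilon$ if $\Ext(X,Y)$ is within statistical distance $\varepsilon$ of uniform whenever $X$ and $Y$ are independent $k$-sources. Such functions were studied by Chor and Goldreich \cite{ChGo}. For $\ell=1$ a random function works with $k=O(\log (n/\varepsilon))$. The problem is to find one that is \emph{explicit}, that is, computable in time polynomial in $n$.

When the error is allowed to be large the problem is solved. Chattopadhyay and Zuckerman \cite{ChZu} reached $k=(\log n)^{O(1)}$, and Li \cite{Li2} reached $k=O(\log n)$ for constant error. In polynomial time this line of work does not give error below $n^{-O(1)}$. Cryptographic applications call for \emph{negligible} error, $\varepsilon=n^{-\omega(1)}$, and obtaining it is a well-known open problem \cite{BCDLT,ChZu}.

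With negligible error much more entropy has been needed. The inner product modulo $2$ works when the rate $k/n$ is a constant greater than $1/2$ \cite{ChGo}. Bourgain \cite{Bo} went slightly below $1/2$, Lewko \cite{Le} reached every rate above $4/9$, and Raz \cite{Raz} showed that one source may be very weak if the other has rate above $1/2$. Very recently Li \cite{Li3} obtained exponentially small error at every positive constant rate, which is the strongest result we know of. His argument uses the approximate duality method of Ben-Sasson and Ron-Zewi \cite{BeRo}. The approximate duality theorem of \cite{BLR} gives up $O(n/\log n)$ bits of entropy, so it says nothing about polynomially small rates.

This leaves the following question. Is there an $\eta>0$ and an explicit two-source extractor with negligible error for entropy
\[
k=n^{1-\eta}\,?
\]
We show that every $\eta<1/4$ is admissible.

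\begin{theorem}\label{Main}
There are absolute constants $C,c>0$ with the following property. Let $n\geq C$ and $k$ be integers with $n^{3/4}(\log n)^C\leq k\leq n$, and put $M=k^2/n^{3/2}$. There is an explicit two-source extractor for entropy $k$ with $\lfloor M^c\rfloor$ output bits and error $2^{-M^c}$. Moreover $M^c\geq(\log n)^2$, so the error is negligible.
\end{theorem}

In particular, for each fixed $\eta<1/4$ the error at entropy $n^{1-\eta}$ is $2^{-n^{\Omega(1)}}$. At constant rate the error in \cite{Li3} is smaller than ours.

The construction is short. We reduce $x,y\in\{0,1\}^n$ modulo $2$, $3$ and $5$, apply a bilinear map in each characteristic, and pass the three results to a known extractor for \emph{three} independent sources. The work lies in showing that the three results behave as if they were independent.

For this we adapt the dichotomy used by Hanson and Petridis \cite{HaPe} to bound $|A+2\cdot A|$, which builds on Katz and Koester \cite{KaKo} and Schoen and Shkredov \cite{ScSh}. Either passing to a fibre produces a saving, or several related sumsets have almost the same size. In the second case the Katz--Koester inclusion yields a set whose doubling is controlled by the missing saving alone. We run this dichotomy on the random linear combinations of a tuple of group elements, and we treat the second case with the theorem of Gowers, Green, Manners and Tao \cite{GGMT}.

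\subsection*{Further results and organisation of the paper}

Section~\ref{Lemmas} collects the tools. Section~\ref{Structure} proves an inverse theorem for long sums and deduces from it a regularity lemma for bilinear maps. Theorem~\ref{Main} follows in Section~\ref{Proof}.

In Section~\ref{Longer} we increase the number of output bits to $\lfloor k/2\rfloor$, and explain where the exponent $3/4$ comes from.

\section{Lemmas}\label{Lemmas}

All groups written additively are finite, commutative and satisfy $30G=0$. Logarithms are natural, and the constants implied by $\ll$ and $O(\cdot)$ are absolute. We write $H$ for Shannon entropy, $I$ for mutual information and $\KL(\cdot\|\cdot)$ for relative entropy, and we put
\[
H_2(X)=-\log\sum_x\PP(X=x)^2,\qquad H_\infty(X)=-\log\max_x\PP(X=x).
\]
Recall that $H_\infty\leq H_2\leq H$, and that adding an independent random variable cannot decrease $H_2$. The sum of $s$ independent copies of $X$ is denoted by $X^{*s}$. The \emph{doubling} of $X$ is $\sigma(X)=H(X_1-X_2)-H(X)\geq0$, where $X_1,X_2$ are independent copies of $X$.

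\subsection{The polynomial Fre\u{\i}man--Ruzsa theorem}

\begin{lemma}[Gowers--Green--Manners--Tao]\label{PFR}
There is an absolute constant $C_0\geq1$ such that for every $G$-valued random variable $X$ there is a subgroup $W\leq G$ with
\[
H(X\bmod W)\leq C_0\sigma(X)\quad\text{and}\quad\log|W|\leq H(X)+C_0\sigma(X).
\]
\end{lemma}

Indeed, \cite[Theorem 1.3]{GGMT} provides a subgroup $W$ such that the entropic Ruzsa distance from $X$ to the uniform distribution on $W$ is $O(\sigma(X))$. This distance equals
\[
H(X\bmod W)+\tfrac12\bigl(\log|W|-H(X)\bigr),
\]
and both bounds follow because $H(X\bmod W)\geq\max\{0,H(X)-\log|W|\}$.

\subsection{The Katz--Koester inclusion}

If $A_z=A\cap(B-z)$, then $A_z-A_z\subseteq(A-A)\cap(B-B)$. The next lemma is the entropy form of this inclusion. It is the computation behind Tao's entropic Balog--Szemer\'edi--Gowers theorem \cite{Ta}.

\begin{lemma}\label{KK}
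Let $U$ and $Z$ be jointly distributed $G$-valued random variables. Averaging over $z$ according to the law of $Z$, we have
\[
\E_z\,\sigma(U\,|\,Z=z)\leq2H(U)+2H(U+Z)-H(Z)-3H(U|Z).
\]
\end{lemma}

\begin{proof}
Let $U_1,U_2$ be conditionally independent copies of $U$ given $Z$. Each of the pairs $(U_1,U_2)$ and $(U_1+Z,U_2+Z)$ determines $U_1-U_2$, and together they determine $(U_1,U_2,Z)$. Submodularity gives
\[
H(U_1-U_2)+H(Z)+2H(U|Z)\leq2H(U)+2H(U+Z).
\]
The average to be bounded is $H(U_1-U_2|Z)-H(U|Z)$, and conditioning does not increase entropy.
\end{proof}

We will also need to transfer a subgroup from one random variable to another.

\begin{lemma}\label{Transfer}
For jointly distributed $G$-valued $U,U'$ and any subgroup $W\leq G$,
\[
H(U'\bmod W)\leq H(U+U')-H(U|U')+2H(U\bmod W).
\]
\end{lemma}

\begin{proof}
Let $\pi:G\to G/W$ be the quotient map. Then $H(U+U')$ is the sum of
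\[
H(\pi(U+U'))\geq H(\pi U')-H(\pi U)
\]
and
\[
H(U+U'\,|\,\pi(U+U'))\geq H(U\,|\,U',\pi U)\geq H(U|U')-H(\pi U).\qedhere
\]
\end{proof}

\subsection{Extractors for three sources}

We use the main theorem of \cite{Li1} in the following form.

\begin{lemma}[Li]\label{Three}
There are absolute constants $C'\geq1$ and $0<c_0\leq1$ such that, for all sufficiently large $N$ and all integers $m$ with $(\log N)^{C'}\leq m\leq N$, there is an explicit function
\[
\Ext_3:(\{0,1\}^N)^3\to\{0,1\}^{\lfloor m/2\rfloor}
\]
whose value on any three independent $m$-sources is within $2^{-m^{c_0}}$ of uniform.
\end{lemma}

\subsection{A bilinear rank condenser}

Bilinear maps of the following kind were studied by Forbes and Guruswami \cite{FoGu}. The proof is the folded Wronskian argument of Guruswami and Kopparty \cite{GuKo}.

\begin{lemma}\label{Condenser}
Let $p\in\{2,3,5\}$ and let $1\leq m\leq d\leq n/3$ be integers. There is an explicit bilinear map $\Phi_p:\F_p^n\times\F_p^n\to\F_p^{q}$, with $q\ll(nm/d)\log n$, such that for all subspaces $V,V'$ of dimension at least $3d$ the span of $\Phi_p(V\times V')$ has dimension at least $m$.
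\end{lemma}

\begin{proof}
Let $\F$ be the smallest extension of $\F_p$ with more than $28n$ elements, and let $\omega$ generate $\F^\times$. Both can be found by exhaustive search. Regard vectors in $\F^n$ as polynomials of degree less than $n$. Put $b=\lceil6n/d\rceil$, so that $4db\leq28n$, and for $0\leq i<b$ let $I_i$ be the set of integers $j$ with $4di\leq j<4d(i+1)$. Define
\[
\Phi_{i,r}(x,y)=\sum_{j\in I_i}\omega^{jr}x(\omega^j)y(\omega^j)\qquad(0\leq i<b,\ 0\leq r<m).
\]
The map $\Phi_p$ lists these $bm$ elements of $\F$ in coordinates over $\F_p$.

We may assume that $V$ and $V'$ have dimension exactly $3d$. Their $\F$-spans $V_\F$ and $V'_\F$ have dimension $3d$ over $\F$. Let $E_i(x)=(x(\omega^j))_{j\in I_i}$, and let $\kappa_i$ be the dimension of the kernel of $E_i$ on $V_\F$. Choose a basis $P_1,\dots,P_{3d}$ of $V_\F$ with distinct degrees $n_1,\dots,n_{3d}$ and consider
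\[
L(\xi)=\det\bigl(P_a(\omega^{j}\xi)\bigr)_{1\leq a\leq3d,\ 0\leq j<3d}.
\]
The coefficient of $\xi^{n_1+\dots+n_{3d}}$ is a non-zero multiple of the Vandermonde determinant of the $\omega^{n_a}$. So $L$ is a non-zero polynomial of degree less than $3dn$. At each point $\xi=\omega^{4di+u}$ with $0\leq u\leq d$ the matrix has corank at least $\kappa_i$, and hence $L$ vanishes there to order at least $\kappa_i$. These points are distinct, so $\sum_i\kappa_i<3n$.

The same holds for the kernel dimensions $\kappa_i'$ on $V'_\F$. Therefore $\kappa_i+\kappa_i'<d$ for some $i$, and the codimensions of $E_i(V_\F)$ and $E_i(V'_\F)$ in $\F^{4d}$ add up to less than $3d$. A non-trivial $\F$-linear combination of $\Phi_{i,0},\dots,\Phi_{i,m-1}$ is a diagonal form in $E_i(x)$ and $E_i(y)$. Its diagonal entries are the values at distinct points of a non-zero polynomial of degree less than $m$, so its rank exceeds $3d$. It cannot vanish on $V_\F\times V'_\F$, nor therefore on $V\times V'$. Hence the vectors $(\Phi_{i,r}(v,v'))_{r<m}$ with $v\in V$ and $v'\in V'$ span $\F^m$ over $\F$, and their $\F_p$-span has dimension at least $m$.
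\end{proof}

\subsection{Small growth of collision entropy}

Lemmas~\ref{PFR} and~\ref{KK} together give a version of Lemma~\ref{PFR} for $H_2$.

\begin{lemma}\label{Collision}
If $H_2(Y^{*2})\leq H_2(Y)+\delta$, then there is a subgroup $W$ with
\[
H_\infty(Y\bmod W)\leq8C_0\delta\quad\text{and}\quad\log|W|\leq H_2(Y)+8C_0\delta.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the law of $Y$. For a random variable $U$ taking values in the support of $\mu$, put
\[
\theta(U)=2\KL(U\|\mu)+H(U)-H_2(Y).
\]
Jensen's inequality shows that $\theta(U)\geq0$.

Condition four independent copies of $Y$ on the event that the first two have the same sum as the last two, and call the result $\mathbf{Y}=(Y_1,Y_2,Y_3,Y_4)$. All the $Y_i$ have the law of $U:=Y_1$. Any three of them determine the fourth, so $\kappa:=3H(U)-H(\mathbf{Y})\geq0$. We have
\[
H_2(Y^{*2})=\KL(\mathbf{Y}\|\mu^{\otimes4})=4\KL(U\|\mu)+4H(U)-H(\mathbf{Y}),
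\]
and so the hypothesis reads
\begin{equation}\label{Three terms}
2\KL(U\|\mu)+\kappa+\theta(U)\leq\delta.
\end{equation}

Let $Z=-(Y_1+Y_2)$ and $U_z=(U\,|\,Z=z)$. Given $Z$, the pairs $(Y_1,Y_2)$ and $(Y_3,Y_4)$ are independent and identically distributed. Thus $H(\mathbf{Y})=H(Z)+2H(U|Z)$, and
\[
H(U|Z)=H(\mathbf{Y})-H(Y_1,Y_2)\geq H(U)-\kappa.
\]
That is, $I(U:Z)\leq\kappa$. Since $U+Z=-Y_2$, Lemma~\ref{KK} gives
\[
\E_z\,\sigma(U_z)\leq4H(U)-H(\mathbf{Y})-H(U|Z)\leq2\kappa.
\]
Also $\E_z\KL(U_z\|\mu)=\KL(U\|\mu)+I(U:Z)$ and $\E_z\theta(U_z)=\theta(U)+I(U:Z)$. By \eqref{Three terms} there is a $z$ with
\[
\sigma(U_z)+\KL(U_z\|\mu)+\theta(U_z)\leq4\delta.
\]
All three terms are non-negative, and in particular $H(U_z)\leq H_2(Y)+4\delta$. Let $W$ be given by Lemma~\ref{PFR} for $U_z$. The bound on $\log|W|$ follows at once, and by the data processing inequality
\[
H_\infty(Y\bmod W)\leq\E\log\frac1{\mu(U_z+W)}\leq\KL(U_z\|\mu)+H(U_z\bmod W)\leq8C_0\delta.\qedhere
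\]
\end{proof}

\section{Structural results}\label{Structure}

The goal of this section is to find, inside any product set, a large product set on which a given bilinear map is equidistributed in a coset. If equidistribution fails then some character is biased. A bias survives when each variable is replaced by a long sum of copies of itself, and it forces one of these sums to be far from uniform. So we first need to understand random variables with a long sum of small entropy.

We begin with a statement about arbitrary tuples. For a random tuple $\bX=(X_1,\dots,X_s)\in G^s$, whose entries need not be independent, and for $a\in\Z_{30}^s$, let $S_a=\sum_ia_iX_i$. Define
\[
h(\bX)=\E_aH(S_a)\quad\text{and}\quad\Psi(\bX)=\min_{W\leq G}\bigl\{\log|W|+H_\infty(\bX\bmod W)\bigr\},
\]
where $a$ is uniform and $\bX\bmod W$ is reduced in every coordinate.

\begin{lemma}\label{Tuples}
For every $s$ and every random tuple $\bX\in G^s$ we have $\Psi(\bX)\leq24C_0\,h(\bX)$.
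\end{lemma}

This is where we use the dichotomy from \cite{HaPe}. The three variables $S_a$, $S_{a'}$ and $S_{a+a'}$ have the same entropy on average. If their fibres are much smaller then we gain by conditioning. If not, the fibres have small doubling and we gain by passing to a quotient. An induction of a similar shape appears in \cite{U4}, and related uses of Lemma~\ref{PFR} at large doubling appear in \cite{CoZa}.

\begin{proof}
For any random variable $Z$ defined jointly with $\bX$, and any subgroup $W$, the definition of $\Psi$ gives
\begin{align}
\Psi(\bX)&\leq H(Z)+\E_z\Psi(\bX\,|\,Z=z),\label{Condition}\\
\Psi(\bX)&\leq\log|W|+\Psi(\bX\bmod W).\label{Quotient}
\end{align}
Fix $s$, and let $\lambda$ be the least constant such that $\Psi\leq\lambda h$ for all $s$-tuples in all groups. It is finite because $\Psi(\bX)\leq\sum_iH(X_i)\leq30^sh(\bX)$.

Let $\bX$ be any $s$-tuple. With $a,a',a''$ independent and uniform, put
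\[
h_1=\E H(S_a)=h(\bX),\qquad h_2=\E H(S_a\,|\,S_{a''}),\qquad h_3=\E H(S_a\,|\,S_{a'},S_{a''}).
\]
Then $h_1\geq h_2\geq h_3$. The saving is $\Delta=h_1-h_3$. Let $\gamma=1/(12C_0)$.

\emph{Case 1}: $\Delta\geq\gamma h_1$. Apply \eqref{Condition} with $Z=(S_{a'},S_{a''})$ and average over $a'$ and $a''$. This gives
\[
\Psi(\bX)\leq2h_1+\lambda h_3\leq(\lambda+2-\gamma\lambda)h_1.
\]

\emph{Case 2}: $\Delta<\gamma h_1$. For each $a$, $a''$ and each value $z$ of $S_{a''}$, let $W=W(a,a'',z)$ be the subgroup given by Lemma~\ref{PFR} for $(S_a\,|\,S_{a''}=z)$. Since $S_a+S_{a''}=S_{a+a''}$ and $a+a''$ is uniform, Lemma~\ref{KK} shows that
\[
\E\,\sigma(S_a\,|\,S_{a''}=z)\leq2h_1+2h_1-h_1-3h_2=3(h_1-h_2).
\]
Consequently
\[
\E\log|W|\leq h_1+3C_0\Delta\quad\text{and}\quad\E H(S_a\bmod W\,|\,S_{a''}=z)\leq3C_0(h_1-h_2).
\]
The subgroup $W$ does not depend on $a'$. Apply Lemma~\ref{Transfer} to $U=S_a$ and $U'=S_{a'}$, conditioned on $S_{a''}=z$. Averaging first over $a'$ and then over the other variables, we obtain
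\[
\E\,h(\bX\bmod W\,|\,S_{a''}=z)\leq h_2-h_3+6C_0(h_1-h_2)\leq6C_0\Delta.
\]
Now use \eqref{Condition} with $Z=S_{a''}$, then \eqref{Quotient}, and then the definition of $\lambda$ in $G/W$. After averaging,
\[
\Psi(\bX)\leq h_1+(h_1+3C_0\Delta)+6C_0\lambda\Delta\leq\Bigl(\frac94+\frac\lambda2\Bigr)h_1.
\]

By the minimality of $\lambda$ we have $\lambda\leq\max\{\lambda+2-\gamma\lambda,\ 9/4+\lambda/2\}$. Hence $\lambda\leq2/\gamma=24C_0$.
\end{proof}

We now turn to sums of independent variables. The point of the next two lemmas is the factor $1/s$ in their conclusions. Put $C_1=720C_0$.

\begin{lemma}\label{Crude}
If $H_\infty(X^{*s})\leq T$, then there is a subgroup $W$ with
\[
\log|W|\leq C_1T\quad\text{and}\quad H_\infty(X\bmod W)\leq C_1T/s.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the law of $X$. Let $\bX$ be a tuple of $s$ independent copies of $X$, conditioned on their sum taking its most likely value. The event on which we condition has probability at least $e^{-T}$, so $\KL(\bX\|\mu^{\otimes s})\leq T$.

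For $J\subseteq\{1,\dots,s\}$, the sum $\sum_{i\in J}X_i$ is determined by the coordinates in $J$, and also by the coordinates outside $J$. Its entropy is therefore at most
\[
I\bigl((X_i)_{i\in J}:(X_i)_{i\notin J}\bigr)\leq\KL(\bX\|\mu^{\otimes s})\leq T.
\]
Every $S_a$ is a sum of $29$ such subset sums, so $h(\bX)\leq29T$. By Lemma~\ref{Tuples} there are a subgroup $W$ and $x_1,\dots,x_s\in G$ such that $\log|W|\leq696C_0T$ and
\[
\PP(X_i\in x_i+W\text{ for all }i)\geq e^{-696C_0T}.
\]
Removing the conditioning gives $\prod_i\mu(x_i+W)\geq e^{-C_1T}$. One of the factors is at least $e^{-C_1T/s}$.
\end{proof}

We will apply this with $T$ a large fraction of $\log|G|$, so the constant in the bound for $\log|W|$ has to be close to $1$.

\begin{lemma}\label{Inverse}
If $H_2(X^{*s})\leq T$, then there is a subgroup $W$ with
\[
\log|W|\leq\tfrac76T\quad\text{and}\quad H_\infty(X\bmod W)\ll T/s.
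\]
\end{lemma}

\begin{proof}
Let $L=\lceil96C_0C_1\rceil$. If $s<2^L$ we take $W=\{0\}$, because $H_\infty(X)\leq H_2(X^{*s})\leq2^LT/s$.

Otherwise let $s_0=\lfloor s/2^L\rfloor$. The numbers $H_2(X^{*2^js_0})$ with $0\leq j\leq L$ are non-decreasing and lie in $[0,T]$. Hence there is an $s'$ with $s/2^{L+1}\leq s'\leq s$ such that $Y=X^{*s'}$ satisfies $H_2(Y^{*2})\leq H_2(Y)+T/L$. Lemma~\ref{Collision} gives a subgroup $W_1$ with
\[
\log|W_1|\leq T+8C_0T/L\quad\text{and}\quad H_\infty(Y\bmod W_1)\leq8C_0T/L.
\]
Lemma~\ref{Crude}, applied in $G/W_1$, gives $W\supseteq W_1$ with $\log|W/W_1|\leq T/12$ and $H_\infty(X\bmod W)\leq T/(12s')$. As $8C_0T/L\leq T/12$, this subgroup is as required.
\end{proof}

For the rest of the section let $n\geq2$ and $q\geq1$, put $G=\Z_{30}^n$ and $\Gamma=\Z_{30}^q$, and fix a bilinear map $\Phi:G\times G\to\Gamma$. For a character $\chi\in\widehat\Gamma$ we write $\chi\Phi$ for the composition.

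A \emph{rectangle} is a non-empty set $R=A\times B\subseteq G\times G$. Its rows are indexed by $A$ and its columns by $B$. Let $V=V(R)$ and $V'=V'(R)$ be the groups generated by $A-A$ and $B-B$. Define
\[
K_\chi=\{v\in V:\chi\Phi(v,v')=1\text{ for all }v'\in V'\},
\]
and define $K'_\chi\leq V'$ symmetrically. Then $\chi\Phi$ induces a non-degenerate pairing between $V/K_\chi$ and $V'/K'_\chi$. In particular these groups have the same order, and we call
\[
\rho=\log|V/K_\chi|=\log|V'/K'_\chi|
\]
the \emph{rank} of $\chi$ on $R$.

A \emph{row reduction} of $R$ along $\chi$ is a rectangle $R_1=A_1\times B$, with $A_1\subseteq A$, such that one of the following holds.
\begin{itemize}
\item[(i)] We have $\rho>0$ and $[V:V(R_1)+K_\chi]\geq e^{3\rho/10}$.
\item[(ii)] We have $\rho=0$, and $\chi\Phi(x,y)$ depends on $x$ on $R$ but not on $R_1$.
\end{itemize}
Column reductions are defined symmetrically, and a \emph{reduction} is either of the two.

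The next lemma is a one-step form of approximate duality \cite{BeRo}, with a loss on the square-root scale discussed in \cite[Section 3]{Lo}. Approximate duality for composite moduli was first considered in \cite{BDL}. The use of H\"older's inequality to pass to long sums follows Bourgain \cite{Bo}.

\begin{lemma}\label{Step}
Let $\beta\geq1$. Suppose that $\chi$ has rank $\rho$ on $R$, that $\chi\Phi$ is not constant on $R$, and that $|\E_R\,\chi\Phi|\geq e^{-\beta}$. Then $R$ has a reduction $R_1$ along $\chi$ with
\[
\log\frac{|R|}{|R_1|}\ll1+\sqrt{\rho\beta}.
\]
\end{lemma}

\begin{proof}
Write $\phi=\chi\Phi$ and fix $(x_0,y_0)\in R=A\times B$.

If $\rho=0$, then $\phi(x,y)\phi(x_0,y_0)=\phi(x,y_0)\phi(x_0,y)$ on $R$. One of the two factors on the right is not constant, say the first. It takes at most $30$ values, and we keep the rows on which it takes its most common value.

Now let $\rho>0$. Let $X$ and $Y$ be independent and uniform on $A$ and $B$, and put
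\[
\bar X=(X-x_0)\bmod K_\chi\in V/K_\chi,\qquad\bar Y=(Y-y_0)\bmod K'_\chi\in V'/K'_\chi.
\]
It is enough to find, for one of these two variables, a subgroup of order at most $e^{7\rho/10}$ with a coset of probability $\exp(-O(\sqrt{\rho\beta}))$. The rows or columns lying over that coset then form the required reduction.

Let $s=\lfloor\sqrt{\rho/(40\beta)}\rfloor$. If $s=0$ the trivial subgroup will do, since $H_\infty(\bar X)\leq\rho\leq\sqrt{40\rho\beta}$. So assume $s\geq1$. Let $\tilde X\in V$ be the difference of two independent copies of $X^{*s}$, and define $\tilde Y\in V'$ in the same way, with all copies independent. Two applications of H\"older's inequality give
\[
\E\,\phi(\tilde X,Y)=\E_Y|\E_X\phi(X,Y)|^{2s}\geq e^{-2s\beta}
\]
and
\[
\E\,\phi(\tilde X,\tilde Y)=\E_{\tilde X}|\E_Y\phi(\tilde X,Y)|^{2s}\geq e^{-4s^2\beta}.
\]
On the other hand, the pairing is non-degenerate, so Cauchy--Schwarz and Parseval's identity on $V/K_\chi$ give
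\[
|\E\,\phi(\tilde X,\tilde Y)|^2\leq\exp\bigl(\rho-H_2(\tilde X\bmod K_\chi)-H_2(\tilde Y\bmod K'_\chi)\bigr).
\]
As $H_2(\bar X^{*s})\leq H_2(\tilde X\bmod K_\chi)$, and likewise for $Y$, it follows that
\[
H_2(\bar X^{*s})+H_2(\bar Y^{*s})\leq\rho+8s^2\beta\leq\tfrac65\rho.
\]
One of the two terms is at most $3\rho/5$. Lemma~\ref{Inverse} with $T=3\rho/5$ finishes the proof, because $\rho/s\ll\sqrt{\rho\beta}$.
\end{proof}

We will apply Lemma~\ref{Step} repeatedly, each time with a character that we do not control. The total cost is bounded as follows.

\begin{lemma}\label{Chains}
Let $R_0'\supseteq R_1\supseteq R_1'\supseteq R_2\supseteq\dots\supseteq R_u$ be rectangles. Suppose that, for $0\leq j<u$, the rectangle $R_{j+1}$ is a reduction of $R_j'$ along a character $\chi_j$ of rank $\rho_j$ on $R_j'$. Then
\[
u\ll q\log n\quad\text{and}\quad\sum_{j<u}\sqrt{\rho_j}\ll\sqrt{nq}.
\]
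\end{lemma}

\begin{proof}
A chain of subgroups of $\widehat\Gamma$ has at most $3q$ strict inclusions. The characters $\chi$ for which $\chi\Phi$ does not depend on $x$ on the current rectangle form a subgroup. It never shrinks, and it grows at each row reduction of rank zero. The same applies to columns, so at most $6q$ steps have $\rho_j=0$.

Fix $r>0$ and let $u_r$ be the number of steps with $r\leq\rho_j<2r$. Each of them lowers $\log|V|+\log|V'|$ by at least $3r/10$. This quantity never increases and is at most $2n\log30$, so $u_r\leq23n/r$.

We claim that also $u_r\leq40q$. For a subgroup $\cC\leq\widehat\Gamma$ and a rectangle $R$ put $K_\cC=\bigcap_{\chi\in\cC}K_\chi$, define $K'_\cC$ likewise, and let
\[
\Theta(\cC,R)=\log[V:K_\cC]+\log[V':K'_\cC]\geq0.
\]
If $R^*\subseteq R$ and $V^*=V(R^*)$, then $K_\cC(R^*)\supseteq V^*\cap K_\cC(R)$, whence
\[
[V^*:K_\cC(R^*)]\leq\frac{[V:K_\cC(R)]}{[V:V^*+K_\cC(R)]}.
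\]
The same holds for columns. So $\Theta$ does not increase on passing to a subrectangle. Moreover, if $\chi\in\cC$ has rank $\rho>0$, then $K_\cC\subseteq K_\chi$, and a reduction along $\chi$ lowers $\Theta$ by at least $3\rho/10$.

Follow the chain, starting with $\cC$ trivial and $\Theta=0$. Just before each of the $u_r$ steps in question, adjoin $\chi_j$ to $\cC$. This changes $\cC$ at most $3q$ times, and each change raises $\Theta$ by at most $2\rho_j<4r$. Each of the steps then lowers $\Theta$ by at least $3r/10$. Hence $3ru_r/10\leq12qr$, which is the claim.

Every positive rank lies between $\log2$ and $n\log30$. Summing over $r=\frac12,1,2,4,\dots$ gives $u\ll q\log n$ and
\[
\sum_{j<u}\sqrt{\rho_j}\leq\sum_r\sqrt{2r}\,\min\{40q,23n/r\}\ll\sqrt{nq}.\qedhere
\]
\end{proof}

Call a rectangle $R$ \emph{$\beta$-regular} if, for every $\chi\in\widehat\Gamma$, either $\chi\Phi$ is constant on $R$ or $|\E_R\,\chi\Phi|<e^{-\beta}$. The last lemma of this section says that a bias of any function can be retained while passing to a regular rectangle.

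\begin{lemma}[Main lemma]\label{MainLemma}
Let $\beta\geq1$ and $0<\varepsilon\leq1$. Let $R_0$ be a rectangle, and let $f:R_0\to[-1,1]$ have average at least $\varepsilon$. There is a $\beta$-regular rectangle $R\subseteq R_0$ such that $\E_Rf\geq\varepsilon/2$ and
\[
\log\frac{|R_0|}{|R|}\ll\sqrt{nq\beta}+q(\log n)\log\frac{2nq}{\varepsilon}.
\]
\end{lemma}

\begin{proof}
Let $J\ll q\log n$ be an integer that exceeds the length $u$ of every chain in Lemma~\ref{Chains}, and put $\varepsilon_j=\varepsilon(1-j/(2J))$.

Suppose that $j<J$ and that $f$ has average at least $\varepsilon_j$ on $R_j$. Choose the subrectangle $R_j'\subseteq R_j$ on which the sum of $f-\varepsilon_{j+1}$ is largest. This sum is at least $\varepsilon|R_j|/(2J)$, and therefore
\[
|R_j'|\geq\frac{\varepsilon}{2J}|R_j|.
\]
The sum is positive and cannot be increased by deleting a row or a column. So $f$ has average at least $\varepsilon_{j+1}$ on every row and on every column of $R_j'$.

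If $R_j'$ is $\beta$-regular, we stop and set $R=R_j'$. Otherwise Lemma~\ref{Step} gives a reduction $R_{j+1}$ of $R_j'$ along some character, of rank $\rho_j$ say. It consists of whole rows or of whole columns of $R_j'$, so $f$ has average at least $\varepsilon_{j+1}$ on it. We have $j+1<J$ by the choice of $J$, and we continue.

The process stops at some $u<J$, and $\E_Rf\geq\varepsilon_{u+1}\geq\varepsilon/2$. Finally
\[
\log\frac{|R_0|}{|R|}\ll J\log\frac{2J}{\varepsilon}+\sum_{j<u}\bigl(1+\sqrt{\rho_j\beta}\bigr),
\]
and Lemma~\ref{Chains} bounds the sum.
\end{proof}

\section[Proof of Theorem 1]{Proof of Theorem~\ref{Main}}\label{Proof}

Let $c_1>0$ be a small absolute constant and take $C$ large. Put
\[
d=\lfloor k/15\rfloor\quad\text{and}\quad m=\lfloor c_1M/\log n\rfloor.
\]
Since $(\log n)^{2C}\leq M\leq\sqrt n$, we have
\begin{equation}\label{m bounds}
(\log n)^C\leq M^{1/2}\leq m\leq\frac{c_1\sqrt n}{\log n}\leq d.
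\end{equation}
Let $\Phi_2,\Phi_3,\Phi_5$ be the maps given by Lemma~\ref{Condenser}. After padding with zeros they have a common output length $q$, and
\begin{equation}\label{q bounds}
m\leq q\ll\frac{nm\log n}{k}\leq\frac{c_1k}{\sqrt n}.
\end{equation}
By the Chinese remainder theorem they combine into one bilinear map
\[
\Phi:\Z_{30}^n\times\Z_{30}^n\to\Gamma=\Z_{30}^q=\F_2^q\times\F_3^q\times\F_5^q.
\]
Encode the elements of each $\F_p^q$ injectively as strings of $3q$ bits. By \eqref{m bounds} and \eqref{q bounds}, Lemma~\ref{Three} applies with $N=3q$. For $x,y\in\{0,1\}^n$, regarded as vectors over each of the three fields, define
\[
\Ext(x,y)=\Ext_3\bigl(\Phi_2(x,y),\Phi_3(x,y),\Phi_5(x,y)\bigr).
\]
This function is explicit. We show that its error for entropy $k$ is at most $\varepsilon=5\cdot2^{-m^{c_0}}$.

Suppose not. Every $k$-source is a convex combination of uniform distributions on sets of size $2^k$ \cite{ChGo}. So there are sets $A_0,B_0\subseteq\{0,1\}^n\subseteq\Z_{30}^n$ of size $2^k$, and a set $Q$ of output strings, of density $\alpha$ say, such that
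\[
f(x,y)=1_Q(\Ext(x,y))-\alpha
\]
has average at least $\varepsilon$ on $R_0=A_0\times B_0$.

Apply Lemma~\ref{MainLemma} with $\beta=3q$. We get a $3q$-regular rectangle $R=A\times B\subseteq R_0$ with $\E_Rf\geq\varepsilon/2$. We have $\log(2nq/\varepsilon)\ll m$, so \eqref{m bounds} and \eqref{q bounds} give
\begin{equation}\label{Cost}
\log\frac{|R_0|}{|R|}\ll q\sqrt n+qm\log n\ll c_1k.
\end{equation}
If $c_1$ is small enough, it follows that $|A|,|B|\geq2^{k/2}$.

Next we determine the distribution of $\Phi$ on $R$. The characters $\chi$ for which $\chi\Phi$ is constant on $R$ form a subgroup $\cC$. Let $\Lambda\leq\Gamma$ be its annihilator. Then $\Phi(R)$ lies in a single coset $g+\Lambda$. Compare the law of $\Phi(x,y)$, for $(x,y)$ uniform in $R$, with the uniform distribution on $g+\Lambda$. Their Fourier coefficients agree on $\cC$, and by regularity they differ by at most $e^{-3q}$ elsewhere. By Parseval's identity and Cauchy--Schwarz their statistical distance is at most
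\[
30^{q/2}e^{-3q}\leq e^{-q}\leq2^{-m^{c_0}}.
\]

The three factors of $\Gamma$ have coprime orders, and so
\[
\Lambda=\Lambda_2\times\Lambda_3\times\Lambda_5\quad\text{with }\Lambda_p\leq\F_p^q.
\]
Hence the three components of a uniform element of $g+\Lambda$ are \emph{independent}, and each is uniform on a coset of the corresponding $\Lambda_p$.

It remains to check that they have enough entropy. For $x,x'\in A$ and $y,y'\in B$,
\[
\Phi(x-x',y-y')=\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y')\in\Lambda.
\]
So $\Lambda_p$ contains $\Phi_p(V_p\times V_p')$, where $V_p$ and $V_p'$ are the spans over $\F_p$ of $A-A$ and $B-B$. Reduction modulo $p$ is injective on $\{0,1\}^n$, so these spaces have at least $2^{k/2}$ elements. Their dimensions are therefore at least $k/(2\log_25)\geq3d$, and Lemma~\ref{Condenser} gives $\dim\Lambda_p\geq m$.

We have shown that on $R$ the input of $\Ext_3$ is within $2^{-m^{c_0}}$ of a triple of independent $m$-sources. By Lemma~\ref{Three},
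\[
\E_Rf\leq2\cdot2^{-m^{c_0}}<\varepsilon/2,
\]
which is a contradiction.

Finally let $c=c_0/3$. By \eqref{m bounds} we have $\varepsilon\leq2^{-M^c}$ and $\lfloor m/2\rfloor\geq M^c$, and we keep the first $\lfloor M^c\rfloor$ output bits. Taking $C\geq1/c$ ensures that $M^c\geq(\log n)^2$. This proves Theorem~\ref{Main}.

\section{Extracting half of the entropy}\label{Longer}

Because the error in Theorem~\ref{Main} is small, the output can serve as the seed of a seeded extractor. We use the following theorem of Guruswami, Umans and Vadhan \cite{GUV}.

\begin{lemma}\label{Seeded}
For all $k\leq n$ and $0<\delta<1/2$ there is an explicit function $F:\{0,1\}^n\times\{0,1\}^t\to\{0,1\}^{\lfloor k/2\rfloor}$, with $t\ll\log(n/\delta)$, such that $F(X,U)$ is within $\delta$ of uniform whenever $X$ is a $k$-source and $U$ is uniform and independent of $X$.
\end{lemma}

\begin{theorem}\label{Long output}
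After adjusting the constants $C$ and $c$, Theorem~\ref{Main} holds with $\lfloor k/2\rfloor$ output bits.
\end{theorem}

\begin{proof}
We use an argument of Barak recorded in \cite{Rao}. Apply Theorem~\ref{Main} with entropy $k_0=\lfloor k/2\rfloor$, and let $M_0=k_0^2/n^{3/2}\geq M/5$. Keep the first $\ell=\lfloor M_0^c/2\rfloor$ output bits and call the resulting extractor $E$. Its error is at most $2^{-2\ell}$.

Let $X$ and $Y$ be independent $k$-sources. For each $z\in\{0,1\}^\ell$, fewer than $2^{k_0}$ strings $x$ satisfy
\[
\PP(E(x,Y)=z)>2^{-\ell}+2^{-2\ell},
\]
since otherwise the uniform distribution on these strings would contradict the error bound for $E$. Outside an event of probability $2^{\ell+k_0-k}\leq2^{-\ell}$, the value $x$ of $X$ satisfies none of these inequalities, and then $E(x,Y)$ is within $2^{-\ell}$ of uniform. So $(X,E(X,Y))$ is within $2^{1-\ell}$ of $(X,U)$, where $U$ is uniform and independent of $X$.

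As $\ell\gg(\log n)^2$, Lemma~\ref{Seeded} provides a function $F$ with seed length at most $\ell$ and error $2^{-\Omega(\ell)}$. Ignoring any surplus seed bits, the function $F(x,E(x,y))$ is a two-source extractor for entropy $k$ with error $2^{-\Omega(\ell)}$.
\end{proof}

The exponent $3/4$ is the result of two requirements. The condenser needs $q$ to be at least about $n/k$. Regularising all $30^q$ characters costs about $q\sqrt n$ bits of entropy in \eqref{Cost}, and this has to be less than $k$. Our argument gives nothing for smaller $k$. In particular it does not settle whether negligible error can be achieved at polylogarithmic entropy.

\begin{thebibliography}{99}

\bibitem[BCDLT]{BCDLT}
A. Ben-Aroya, E. Chattopadhyay, D. Doron, X. Li and A. Ta-Shma.
\newblock A new approach for constructing low-error, two-source extractors.
\newblock In {\em 33rd Computational Complexity Conference}, 2018.

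\bibitem[BLR]{BLR}
E. Ben-Sasson, S. Lovett and N. Ron-Zewi.
\newblock An additive combinatorics approach relating rank to communication complexity.
\newblock {\em J. ACM}, 61(4), 2014.

\bibitem[BeRo]{BeRo}
E. Ben-Sasson and N. Ron-Zewi.
\newblock From affine to two-source extractors via approximate duality.
\newblock {\em SIAM J. Comput.}, 44(6), 2015.

\bibitem[BDL]{BDL}
A. Bhowmick, Z. Dvir and S. Lovett.
\newblock New bounds for matching vector families.
\newblock {\em SIAM J. Comput.}, 43(5), 2014.

\bibitem[Bo]{Bo}
J. Bourgain.
\newblock More on the sum-product phenomenon in prime fields and its applications.
\newblock {\em Int. J. Number Theory}, 1(1):1--32, 2005.

\bibitem[ChZu]{ChZu}
E. Chattopadhyay and D. Zuckerman.
\newblock Explicit two-source extractors and resilient functions.
\newblock {\em Ann. of Math.}, 189(3):653--705, 2019.

\bibitem[ChGo]{ChGo}
B. Chor and O. Goldreich.
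\newblock Unbiased bits from sources of weak randomness and probabilistic communication complexity.
\newblock {\em SIAM J. Comput.}, 17(2):230--261, 1988.

\bibitem[CoZa]{CoZa}
A. Cohen and D. Zakharov.
\newblock Moderate-doubling sets in $\F_2^n$ intersect subspaces.
\newblock arXiv:2512.19884, 2025.

\bibitem[FoGu]{FoGu}
M. A. Forbes and V. Guruswami.
\newblock Dimension expanders via rank condensers.
\newblock In {\em APPROX/RANDOM}, 2015.

\bibitem[GGMT]{GGMT}
W. T. Gowers, B. Green, F. Manners and T. Tao.
\newblock Marton's conjecture in abelian groups with bounded torsion.
\newblock arXiv:2404.02244, 2024.

\bibitem[GuKo]{GuKo}
V. Guruswami and S. Kopparty.
\newblock Explicit subspace designs.
\newblock {\em Combinatorica}, 36(2):161--185, 2016.

\bibitem[GUV]{GUV}
V. Guruswami, C. Umans and S. Vadhan.
\newblock Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes.
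\newblock {\em J. ACM}, 56(4), 2009.

\bibitem[HaPe]{HaPe}
B. Hanson and G. Petridis.
\newblock A question of Bukh on sums of dilates.
\newblock {\em Discrete Anal.}, Paper No. 13, 2021.

\bibitem[KaKo]{KaKo}
N. H. Katz and P. Koester.
\newblock On additive doubling and energy.
\newblock {\em SIAM J. Discrete Math.}, 24(4):1684--1693, 2010.

\bibitem[Le]{Le}
M. Lewko.
\newblock An explicit two-source extractor with min-entropy rate near $4/9$.
\newblock {\em Mathematika}, 65(4), 2019.

\bibitem[Li1]{Li1}
X. Li.
\newblock Three-source extractors for polylogarithmic min-entropy.
\newblock In {\em 56th IEEE Symposium on Foundations of Computer Science}, 2015.

\bibitem[Li2]{Li2}
X. Li.
\newblock Two source extractors for asymptotically optimal entropy, and (many) more.
\newblock In {\em 64th IEEE Symposium on Foundations of Computer Science}, 2023.

\bibitem[Li3]{Li3}
X. Li.
\newblock Asymptotically optimal two source extractors for arbitrary constant entropy rate.
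\newblock arXiv:2611.32086, 2026.

\bibitem[Lo]{Lo}
S. Lovett.
\newblock Recent advances on the log-rank conjecture in communication complexity.
\newblock arXiv:1403.8106, 2014.

\bibitem[Rao]{Rao}
A. Rao.
\newblock An exposition of Bourgain's 2-source extractor.
\newblock Electronic Colloquium on Computational Complexity, TR07-034, 2007.

\bibitem[Raz]{Raz}
R. Raz.
\newblock Extractors with weak random seeds.
\newblock In {\em 37th ACM Symposium on Theory of Computing}, 2005.

\bibitem[ScSh]{ScSh}
T. Schoen and I. D. Shkredov.
\newblock Higher moments of convolutions.
\newblock {\em J. Number Theory}, 133(5):1693--1737, 2013.

\bibitem[Ta]{Ta}
T. Tao.
\newblock Sumset and inverse sumset theory for Shannon entropy.
\newblock {\em Combin. Probab. Comput.}, 19(4):603--639, 2010.

\bibitem[U4]{U4}
A polynomial inverse theorem for the $U^4(\mathbf{F}_p^n)$-norm.
\newblock arXiv:2612.13906, 2026.

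\end{thebibliography}

\end{document}
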